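# Logarithmic corrections and cluster sizes for critical inverse-square percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider long-range percolation on $\mathbb Z$ in which neighbours are joined with probability $p$, and vertices at distance $t\ge2$ with probability $1-e^{-\beta/t^2}$. For all $p$ close to $1$, we determine its behaviour at the critical value $\beta_c$. The infinite cluster has density exactly $\theta=\beta_c^{-1/2}$, and the truncated two-point function is asymptotic to $\theta^2/(4\ln n)$. This confirms the prediction of the renormalisation group. We also show that the next largest clusters in $\{1,\dots,n\}$ have sizes of order $n/\ln^2n$, with a Poisson limit.

## 1 Introduction

We study one-dimensional percolation at its critical point, when the probability of an edge decays like the inverse square of its length. This is the fastest power-law decay that allows a phase transition. Newman and Schulman [13] proved that the transition occurs. Aizenman and Newman [2] proved that it is discontinuous, as Thouless [15] had argued for the Ising chain: the density $\theta$ of the infinite cluster either vanishes or satisfies $\beta\theta^2\ge1$. See [1] for Ising and Potts models, [9] for short proofs, and [11] for a recent model with the same decay and dependent edges.

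These theorems say little about the critical point itself. The renormalisation group of Anderson, Yuval and Hamann [3], extended to Potts models by Cardy [8], predicts a transition of Kosterlitz–Thouless type. At criticality one should have $\beta\theta^2=1$, and truncated correlations should decay like $1/\ln n$; see [7] for the Ising case. Imbrie and Newman [12] came closest to this picture. For strong nearest-neighbour bonds, they established an intermediate phase in which truncated correlations decay like a power with arbitrarily small exponent. We know of no proof of the predicted critical behaviour.

The purpose of this work is to prove it for percolation with strong nearest-neighbour bonds. We also find the sizes of the next largest clusters in a finite interval.

Our approach comes from the work of Berzunza and Holmgren [6] on random split trees, which extends a theorem of Bertoin [5] on recursive trees. They treat percolation as a static problem. The edges whose removal would detach a large piece are so numerous that their number obeys a law of large numbers, so the removed ones form a Poisson process. A second law of large numbers gives the size of each detached cluster, and the largest clusters are among those found in this way.

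On the line, the role of a removed edge is played by a *wall*, a place where the large clusters to the left and right are not joined. The pairs of vertices that could bridge a wall obey a law of large numbers, and a large finite cluster is a piece detached by two walls. The new difficulty is that the probability of a wall is not a parameter of the model. Detached pieces lower the density, and this makes further walls more likely. We have to follow this feedback to second order.

### 1.1 Inverse-square percolation

Let $p\in(0,1)$ and $\beta>0$. Each pair $\{x,z\}\subset\mathbb Z$ is an open edge, independently, with probability $p$ if $|x-z|=1$ and with probability $1-e^{-\beta/|x-z|^2}$ otherwise. Let $\mathcal C(x)$ be the cluster of $x$, and set
$$\theta_m=\mathbb P(|\mathcal C(0)|\ge m),\qquad \theta=\lim_{m\to\infty}\theta_m,\qquad \beta_c(p)=\inf\{\beta:\theta>0\}.$$

We use two known results.

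* For every $\beta>1$, one has $\theta>0$ if $p$ is close enough to $1$ [13].
* For every $p<1$, $\theta>0$ implies $\beta\theta^2\ge1$ [2].

Each $\theta_m$ is continuous and increasing in $\beta$, so $\theta$ is right-continuous. It follows that
$$\lim_{p\uparrow1}\beta_c(p)=1,\qquad\text{and}\qquad\beta\theta^2\ge1\ \text{ at }\ \beta=\beta_c(p).\tag{1}$$

### 1.2 Main results

**Theorem 1.** *There is $p_0<1$ such that the following holds for $p\in[p_0,1)$ and $\beta=\beta_c(p)$. One has $\beta\theta^2=1$ and, as $n\to\infty$,*
$$\mathbb P\big(n\le|\mathcal C(0)|<\infty\big)\sim\frac{\theta}{4\ln n},\qquad \mathbb P\big(n\in\mathcal C(0),\ |\mathcal C(0)|<\infty\big)\sim\frac{\theta^2}{4\ln n}.$$

Let $C_0^{(n)}\ge C_1^{(n)}\ge\cdots$ be the cluster sizes of the subgraph induced by $\{1,\dots,n\}$.

**Theorem 2.** *Let $p\in[p_0,1)$ and $\beta=\beta_c(p)$. Then $C_0^{(n)}/n\to\beta^{-1/2}$ in probability. Furthermore, for every fixed $i\in\mathbb N$,*
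$$\Big(\frac{\ln^2n}{n}C_1^{(n)},\dots,\frac{\ln^2n}{n}C_i^{(n)}\Big)\xrightarrow{\ d\ }(\mathrm x_1,\dots,\mathrm x_i),$$
*where $\mathrm x_1>\mathrm x_2>\cdots$ are the atoms of a Poisson process on $(0,\infty)$ with intensity $\frac14\beta^{-1/2}x^{-2}\,dx$.*

The intensity has the same form as for trees [5, 6]. The scale is $n/\ln^2n$ rather than $n/\ln n$ because two walls are needed.

We expect both theorems to hold for every $p<1$, but we do not prove this. We need $p$ close to $1$ to start an induction on scales and to keep the density close to $1$. There is a similar restriction, to small activity, in Falco's construction of the Kosterlitz–Thouless line of the Coulomb gas [10].

The proof justifies the flow
$$\frac{dY}{dl}=(1-K)Y-Y^2,\qquad\frac{dK}{dl}=-2Y^2,$$
where $l$ is the logarithm of the scale, $Y$ measures the density of walls, and $K$ is $\beta$ times the squared density of large clusters. These are Cardy's equations [8] at the percolation value $q=1$. Multiscale arguments with good and bad blocks go back, for this model, to [13, 12, 9].

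The paper is organised as follows. In Section 2 we deduce Theorem 1 from a recursion, Proposition 1, which is proved in Section 3. Section 4 contains the proof of Theorem 2. We write $A\lesssim B$ for $A=O(B)$, and *dyadic* means a power of two.

## 2 Proof of Theorem 1

### 2.1 The density of walls

Let $G_\rho$ be the graph of open edges of length at most $\rho$, and let $\mathcal C_\rho(x)$ be the cluster of $x$ in it. Diameters are Euclidean. A $G_\rho$-cluster is *large* if its diameter is at least $100\rho$, and *small* otherwise. Let $D_\rho$ be the union of the large clusters, and put $\vartheta(\rho)=\mathbb P(0\in D_\rho)$. The edges within distance $101\rho$ of $x$ determine whether $x\in D_\rho$, and they determine $\mathcal C_\rho(x)$ if it is small.

A *$\rho$-interval* is an interval $[a,a+20\rho]$ with $a\in\rho\mathbb Z$. It is *good* if the subgraph of $G_\rho$ that it induces has exactly one cluster of diameter at least $5\rho$, and this cluster comes within $3\rho$ of both ends. Otherwise it is *bad*. Let $b(\rho)$ be the probability that it is bad.

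For $m$ dyadic and $\eta\in(0,1)$, set
$$R=2^{\lfloor10^{-3}\log_2(1/\eta)\rfloor},\qquad\ell=m/R,\qquad r=R^{10}m,\qquad K=K(m)=\beta\theta_m^2 .$$
Let $f(t)$ be the probability that no path of $G_r$ joins $D_\ell\cap(-\infty,0]$ to $D_\ell\cap[t,\infty)$. We measure the density of walls by
$$y(m,\eta)=(r/m)^K\big(f(2m)-f(m)\big)\ge0 .$$
The difference cancels boundary effects, and the prefactor compensates for bridging by edges longer than $m$.

Put $\gamma=10^{-5}$ and $c=1/2000$. For $1\le\beta\le1+10^{-6}$, call $(m,\eta)$ *admissible* if
$$m\ge\eta^{-20},\qquad K(m)\ge1,\qquad y(m,\eta)<2\eta,$$
and if for every dyadic $\rho\le m$,
$$b(\rho)<\eta^{1-\gamma}(m/\rho)^\gamma,\qquad\vartheta(\rho)>1-10^{-4}.$$

**Proposition 1.** *There is $\eta_0>0$ such that the following holds, with absolute implied constants, whenever $(m,\eta)$ is admissible and $\eta\le\eta_0$. Write $y=y(m,\eta)$.*

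*(i) For every $\eta'\in[2^{-\gamma}\eta,\eta]$,*
$$y(2m,\eta')=2^{1-K}y-a(K)y^2+O(\eta^{2+c}),$$
*where $a$ is a continuous positive function on $[1,2]$ with $a(1)=e^{-1}\ln2$.*

*(ii) $\displaystyle\theta_m-\theta_{2m}=\theta_me^{-2K}y^2\int_{1/\theta_m}^{2/\theta_m}s^{1-2K}\,ds+O(\eta^{2+c})$.*

*(iii) $b(2m)=O(\eta)$ and $\vartheta(2m)=\theta_m+O(\eta^{3/2})$.*

*(iv) For $m/2<n\le m$, $\ \mathbb P(n\in\mathcal C(0),|\mathcal C(0)|<\infty)=\theta_m(\theta_m-\theta)+O(\eta^{1+c})$.*

We postpone the proof to Section 3. Decreasing $\eta_0$ if necessary, part (iii) and $\theta_m\ge\beta^{-1/2}$ show that
$$(2m,\eta')\text{ is admissible as soon as }K(2m)\ge1\text{ and }y(2m,\eta')<2\eta'.\tag{2}$$

### 2.2 The flow at the critical point

Fix a dyadic $m_0\ge\eta_0^{-20}$. As $p\uparrow1$, all nearest-neighbour edges in a fixed interval are open with probability tending to $1$. By (1), there is thus $p_0<1$ such that $(m_0,\eta_0)$ is admissible for all $p\in[p_0,1)$ and $\beta=\beta_c(p)$. Fix such $p$ and $\beta$, and define
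$$m_k=2^km_0,\qquad K_k=K(m_k),\qquad y_k=y(m_k,\eta_k),\qquad\eta_{k+1}=\max\big\{2^{-\gamma}\eta_k,\min(\eta_k,y_k)\big\}.$$

**Lemma 1.** *Every $(m_k,\eta_k)$ is admissible, $\eta_k\to0$, and $\beta\theta^2=1$.*

*Proof.* By (1), $K_k\ge1$ for all $k$. Suppose that $(m_k,\eta_k)$ is admissible. Proposition 1(i) gives, with an absolute constant $a_0>0$,
$$y_{k+1}\le y_k-a_0\eta_k^2\quad\text{if }y_k\ge\eta_k/2.\tag{3}$$
If $y_k\ge\eta_k$, then $y_{k+1}<2\eta_k=2\eta_{k+1}$. Otherwise $y_{k+1}\le y_k+O(\eta_k^2)<2\eta_{k+1}$. So admissibility persists by (2).

If $\eta_k$ had a positive limit, then $y_k\ge\eta_k/2$ for all large $k$, and (3) would make $y_k$ negative. Hence $\eta_k\to0$.

Suppose now that $\beta\theta^2=1+2\delta$ with $\delta>0$. Note that $\delta<\gamma$. Choose $k$ so that $\eta_k$ is very small in terms of $\delta$. The quantities in the definition of admissibility are continuous in $\beta$. For $f$, this holds because the distance to a point crossed by no edge of $G_r$ has an exponential tail, locally uniformly in $\beta$. Hence $(m_k,\eta_k)$ is also admissible for some $\beta'<\beta$, with $K(m_k)>1+3\delta/2$.

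At $\beta'$, keep doubling $m$, but now multiply $\eta$ by $2^{-\delta/2}$ at each step. While $K\ge1+\delta$, Proposition 1(i) gives
$$y(2m,\eta')\le2^{1-\delta}\eta+O(\eta^2)<2\eta'.$$
By part (ii), the total decrease of $K$ is $O(\eta_k^2/\delta)<\delta/2$. So the induction never stops, and $\theta>0$ at $\beta'$. This contradicts $\beta'<\beta_c$. ∎

**Lemma 2.** *For large $k$, $\eta_k/2\le y_k<2\eta_k$. Moreover,*
$$K_k-1\sim\frac{y_k}{e}\sim\frac1{2\ln m_k}.$$

*Proof.* We first bound $b(\rho)$ from below. Let $Z$ count the gaps between consecutive integers of $[5\rho,15\rho]$ that no edge of $G_\rho$ crosses. One gap has this property with probability of order $\rho^{-\beta}$. Two gaps at distance $s$ both have it with probability $O(\rho^{-\beta}/s)$. By the second moment method,
$$b(\rho)\ge\mathbb P(Z>0)\gtrsim\rho^{1-\beta}/\ln\rho,$$
with a constant depending on $p$.

If $y_k<\eta_k/2$ for all large $k$, then $\eta_k\lesssim m_k^{-\gamma}$. This contradicts Proposition 1(iii), since $\beta-1<\gamma$. So $y_k\ge\eta_k/2$ for some arbitrarily large $k$. For such $k$ we have $y_{k+1}\ge2^{-\gamma}y_k$, because $K_k\to1$. As $\eta_{k+1}$ either equals $2^{-\gamma}\eta_k$ or is at most $y_k$, we get $y_{k+1}\ge\eta_{k+1}/2$. This proves the first claim.

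Put $Y_k=y_k/e$, $X_k=K_k-1\ge0$ and $h=\ln2$. Both sequences tend to $0$, and Proposition 1 now gives
$$Y_{k+1}=Y_k-(h+o(1))Y_k(X_k+Y_k),\qquad X_{k+1}=X_k-(2h+o(1))Y_k^2 .$$
Thus $E_k=X_k-Y_k$ satisfies
$$E_{k+1}=E_k+hY_kE_k+o\big(Y_k(|E_k|+Y_k)\big).$$
Fix $\varepsilon>0$. If $|E_k|\ge\varepsilon Y_k$ for some sufficiently large $k$, then $|E_{k+1}|>|E_k|$ while $Y_{k+1}<Y_k$. The inequality then persists and $|E_k|$ increases forever, which is impossible. Hence $X_k\sim Y_k$. It follows that $1/Y_{k+1}-1/Y_k\to2h$, which proves the lemma. ∎

*Proof of Theorem 1.* The equality $\beta\theta^2=1$ is in Lemma 1. By Lemma 2,
$$\theta_{m_k}-\theta\sim\frac\theta2(K_k-1)\sim\frac{\theta}{4\ln m_k}.$$
The first asymptotic formula follows by monotonicity, and the second from Proposition 1(iv). ∎

## 3 Proof of Proposition 1

Throughout this section, $(m,\eta)$ is admissible and $\eta$ is small. Recall that $R$ is of order $\eta^{-1/1000}$. For dyadic $\rho\in[\eta^{10}m,m]$, admissibility gives
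$$b(\rho)\le\eta^{1-11\gamma},\qquad\text{so that}\qquad b(\rho)\le R\eta\quad\text{and}\quad b(\rho)^2\le R^{1/4}\eta^2.$$

### 3.1 Laws of large numbers

Call a union of consecutive good $\rho$-intervals a *run*. The spanning cluster of a good interval contains a path of diameter at least $5\rho$ inside the next interval. Hence the spanning clusters of a run lie in one cluster of the subgraph it induces. We call this cluster its *backbone*. Every $G_\rho$-path of diameter at least $5\rho$ in the run is joined to the backbone inside one of the good intervals.

In particular, each extreme point of a large cluster lies in a bad interval, namely one that has this point near its centre. Disjoint intervals are independent. Therefore, for $M\ge100$,
$$\mathbb P\big(\text{a }G_\rho\text{-cluster of diameter in }[100\rho,M\rho]\text{ meets }[0,\rho]\big)\lesssim M^2b(\rho)^2.\tag{4}$$

Write $D=D_\ell$ and $\vartheta=\vartheta(\ell)$. The *blocks* are the intervals $[j\ell,(j+1)\ell)$. Define
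$$\chi(\rho)=\rho^{-1}\,\mathbb E\big[|\mathcal C_\rho(0)|;\,0\notin D_\rho\big],\qquad\delta_j=\max_I\big||D\cap I|-\vartheta|I|\big|,$$
where $I$ ranges over the subintervals of block $j$.

**Lemma 3.**

*(a) For dyadic $\rho\in[\eta^5m,m]$, $\ \chi(\rho)+\mathbb P(0\in D_\rho\triangle D_{2\rho})\le R^{1/2}\eta^2$.*

*(b) $\mathbb E\delta_j\le R\eta^2\ell$. Also, for $n\ge m/2$,*
$$\mathbb E\Big|\frac1m\sum_{x=0}^{m-1}\mathbf 1_{\{x,\,x+n\in D\}}-\vartheta^2\Big|\le R\eta^2 .$$

*(c) The events $\{0\in D,\ |\mathcal C_\ell(0)|<2m\}$ and $\{0\in D\}\triangle\{|\mathcal C(0)|\ge m\}$ have probability $O(R^3\eta^2)$. In particular, $K=\beta\vartheta^2+O(R^3\eta^2)$.*

*Proof.* (a) Let $\rho\in[\eta^{7.9}m,m]$, and let $\rho_0$ be dyadic and of order $\eta^2\rho$. A point outside $D_\rho$ is either outside $D_{\rho_0}$, or in $D_\sigma\setminus D_{2\sigma}$ for some dyadic $\sigma\in[\rho_0,\rho)$. Apply Chebyshev's inequality to the first kind of point, using $\vartheta(\rho_0)>1-10^{-4}$. Apply Markov's inequality and (4) to the second kind. This gives
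$$\mathbb P\big(|[0,\rho)\setminus D_\rho|>3\cdot10^{-4}\rho\big)\lesssim R^{1/3}\eta^2.$$

Hence, outside a $G_\rho$-measurable event of probability $O(R^{1/3}\eta^2)$, two things hold in $[-300\rho,300\rho]$:

* no interval $[j\rho,(j+1)\rho)$ has more than $3\cdot10^{-4}\rho$ points outside $D_\rho$;
* no $G_\rho$-cluster meeting this range has diameter in $[100\rho,200\rho]$.

If moreover $0\notin D_{2\rho}$, then $\mathcal C_{2\rho}(0)$ is a union of small $G_\rho$-clusters. For $|x|\le200\rho$,
$$\sum_{z\notin D_\rho,\ \rho<|z-x|\le2\rho}\frac{\beta|\mathcal C_\rho(z)|}{|z-x|^2}\le\beta\cdot12\cdot10^{-4}\cdot100<\frac16 .$$
Condition on $G_\rho$ and sum over self-avoiding chains of small clusters. The expected size of this union is at most $\frac65|\mathcal C_\rho(0)|$. Thus
$$\chi(2\rho)\le0.6\,\chi(\rho)+O(R^{1/3}\eta^2).$$
We have $\chi\le100$, and $0.6^j\le\eta^2$ once $2^j\ge\eta^{-2.8}$. So $\chi(\rho)\lesssim R^{1/3}\eta^2$ for $\rho\ge\eta^5m$.

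Finally, $0\in D_{2\rho}\setminus D_\rho$ requires an edge longer than $\rho$ at a small cluster $\mathcal C_\rho(0)$. This has probability at most $2\beta\chi(\rho)$. The opposite difference is bounded by (4).

(b) Let $\rho_0$ be dyadic and of order $\eta^4\ell$. By (a), $\mathbb P(0\in D\triangle D_{\rho_0})\lesssim R^{1/2}\eta^2\ln(1/\eta)$. The set $D_{\rho_0}$ has range of dependence $O(\rho_0)$. Split a block into pieces of that length, and apply Doob's inequality to the even and odd pieces separately. The expected maximal discrepancy of $D_{\rho_0}$ is then $O(\sqrt{\rho_0\ell})=O(\eta^2\ell)$. The second bound follows in the same way, since the average for $D_{\rho_0}$ has variance $O(\rho_0/m)$.

(c) With probability $1-O(R^3\eta^2)$, the interval $[-4m,4m]$ contains no two disjoint bad $\ell$-intervals, and $D$ has density at least $0.9$ in each of its blocks. On this event, a large cluster containing $0$ contains a backbone that reaches one end of the interval, and it has at least $2m$ points. On the other hand, if $0\notin D$, then $|\mathcal C(0)|\ge m$ requires an edge longer than $\ell$ at $\mathcal C_\ell(0)$. This has probability at most $2\beta\chi(\ell)$. ∎

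Let $\Lambda=[-R^{11}m,R^{11}m]$. For disjoint sets $A,B$ and $\ell\le s<s'$, put
$$J_s^{s'}(A,B)=\beta\sum_{x\in A,\,z\in B}|x-z|^{-2}\mathbf 1_{\{s<|x-z|\le s'\}}.$$
The probability that none of these pairs is open is $\exp(-J_s^{s'}(A,B))$. The function $x\mapsto J_s^{s'}(\{x\},B)$ is $O(1/s)$, and so is its variation over a block. Summation by parts in each variable therefore gives, for disjoint intervals $A,B\subset\Lambda$,
$$\big|J_s^{s'}(A\cap D,B\cap D)-\vartheta^2J_s^{s'}(A,B)\big|\lesssim s^{-1}\sum_j\delta_j,\tag{5}$$
where the sum is over the blocks of $\Lambda$.

### 3.2 One and two walls

From now on, clusters are $G_\ell$-clusters unless stated otherwise. We use the following terms.

* An edge is *long* if it is longer than $\ell$.
* A *hub* is a small cluster incident to at least two open long edges.
* A *defect* is a bad $\ell$-interval.
* Block $j$ is *rough* if $\delta_j>\eta^{1/4}\ell$, or if it meets a hub or a small cluster with more than $\eta^{1/4}\ell$ points.
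* A point $z\in\ell\mathbb Z$ is a *site* if a defect starts at $z$ and none starts in $[z-100\ell,z)$.
* A *group* is a family of defects contained in $[z,z+40\ell]$, the first of which starts at $z$.

We call an event *negligible* if its probability is $O(\eta^{2.4})$.

**Lemma 4.** *Outside a negligible event, at most $R^{13}$ open long edges touch $\Lambda$, and one of the following holds.*

*(A) All defects and rough blocks in $\Lambda$ lie in one interval of length $3000\ell$.*

*(B) There is no rough block in $\Lambda$, and the defects form two groups more than $2000\ell$ apart.*

*Outside an event of probability $O(\eta^{1.4})$, the following stronger statement holds.*

*(A$_0$) There is no rough block in $\Lambda$, and the defects form at most one group.*

*Proof.* The number of long edges is a sum of independent indicators with mean $O(R^{12})$, which gives the first claim.

Let $U_j=\delta_j/\ell+\ell^{-2}\sum_B|B|^2$, where $B$ ranges over the small clusters meeting block $j$. This variable depends only on $G_\ell$ within distance $300\ell$ of the block. By Lemma 3, $\mathbb EU_j\lesssim R\eta^2$.

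Given $G_\ell$, a small cluster $B$ is a hub with probability $O(|B|^2/\ell^2)$. Two distinct small clusters $B,B'$ are both hubs with probability $O(|B|^2|B'|^2/\ell^4)$. The second bound covers shared edges too, since an open long edge joins $B$ to $B'$ with probability $O(|B||B'|/\ell^2)$. So block $j$ is rough with conditional probability $O(\eta^{-1/2}U_j)$. Blocks $i,j$ at distance at least $1000\ell$ are both rough with conditional probability $O(\eta^{-1}U_iU_j)$.

There are $O(R^{12})$ blocks in $\Lambda$. Hence each of the following is negligible:

* three pairwise disjoint defects;
* a rough block at distance at least $1000\ell$ from a defect;
* two rough blocks at distance at least $1000\ell$.

If none of these occurs, then (A) or (B) holds. Finally, the probability of any rough block, or of two disjoint defects, is $O(\eta^{1.4})$. ∎

In cases (A$_0$) and (B), the groups separate $\Lambda$ into at most three runs. Call the clusters of their backbones *pieces*. Away from the ends of $\Lambda$, the properties of backbones give the following description.

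* Every cluster other than a piece has diameter less than $15\ell$.
* The pieces on the two sides of a site $z$ coincide if a $G_\ell$-path crosses $\Delta_z=[z-50\ell,z+50\ell]$. Otherwise neither extends through $\Delta_z$.
* Since there are no hubs, a path passes from one piece to another only along a single long edge.

Let $\bar r=2^{11}r$. Paths that leave $\Lambda$ cause no difficulty below. Indeed, a $G_{\bar r}$-path crossing a stretch of length $3\bar r$ without defects or hubs must meet its backbone.

For an interval $\Delta=[a,d]$ of length at least $100\ell$ that is not crossed by a $G_\ell$-path, let $\mathcal L_\Delta$ be the union of the large clusters meeting $(-\infty,a]$. Let $\mathcal R_\Delta$ be the union of those meeting $[d,\infty)$. These two sets are disjoint.

A site $z$ is a *wall at scale $s$* if $\Delta_z$ is not crossed and no open edge of length at most $s$ joins $\mathcal L_{\Delta_z}$ to $\mathcal R_{\Delta_z}$. Put $q=\ell R^{1/2}$ and
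$$\omega_z=\mathbb P(z\text{ is a wall at scale }q\mid G_\ell),\qquad w=\mathbb E\omega_0,\qquad u=w\,(m/\ell)(q/m)^K.$$
The variable $\omega_z$ depends only on $G_\ell$ within distance $2q$ of $z$.

**Lemma 5.** *Let $z<z'$ be points of $\ell\mathbb Z\cap[-200r,200r]$, and let $q\le r'\le\bar r$.*

*(a) The probability that (A$_0$) holds and $z$ is a wall at scale $r'$ is*
$$w(q/r')^K\big(1+O(R^{-1/2})\big)+O(\eta^{1.4}).$$

*(b) Suppose that $s=z'-z\ge5q$. The probability that (B) holds and both $z,z'$ are walls at scale $r'$ is*
$$w^2\exp\Big(-K\int_q^{r'}\frac{t+\min(t,s)}{t^2}\,dt\Big)\big(1+O(R^{-1/2})\big)+O(\eta^{2.4}).$$
*The same formula, with $2\min(t,s)$ as the numerator, gives the probability that (B) holds with sites $z,z'$ and the middle piece is not connected in $G_{r'}$ to either of the others.*

*(c) $u=y+O(\eta R^{-1/2})$.*

*Proof.* Condition on $G_\ell$. The edges of length at most $q$ contribute the factor $\omega_z$ in (a), and $\omega_z\omega_{z'}$ in (b).

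For longer edges, we may replace each piece by the part of $D$ between its sites. This moves $O(\ell)$ points and changes the exponent by $O(\ell/q)=O(R^{-1/2})$. In the absence of rough blocks, (5) and Lemma 3(c) let us replace $D$ by its density, at an even smaller cost. There are $t$ pairs at distance $t$ across one site, and $t+\min(t,s)$ across at least one of two sites. There are $2\min(t,s)$ with exactly one end between the two sites.

This gives the stated exponents. The variables $\omega_z$ and $\omega_{z'}$ are independent. Removing the restriction to (A$_0$) or (B) costs the additive errors, by Lemma 4; note that (A) is impossible when there are two sites at distance $s$.

For (c), assume (A$_0$). The event with probability $f(2m)-f(m)$ requires a wall at scale $r$ in $[m-50\ell,2m+50\ell]$. It is implied by such a wall in $[m+50\ell,2m-50\ell]$. Summing (a) over sites gives $y=u(1+O(R^{-1/2}))+O(\eta^{1.3})$, and $y<2\eta$. ∎

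We next count the detached pieces. The *anchor* of a finite $G_r$-cluster is its leftmost point in $D$, or its leftmost point if it misses $D$. Let $N(v)$ be the expected number of small $G_r$-clusters with at least $vm$ points and anchor in $[0,m)$.

**Lemma 6.** *Fix $v_0\in(0,1/2]$. Uniformly for $v\in[v_0,1/v_0]$,*
$$N(v)=e^{-2K}y^2\int_{v/\theta_m}^\infty s^{-2K}\,ds+O(\eta^{2+c}).$$
*Outside a negligible event, at most one small $G_r$-cluster with at least $v_0m$ points meets $[-10^3r,10^3r]$, and every large $G_r$-cluster meeting this interval has at least $2m$ points.*

*Proof.* Work outside the negligible event of Lemma 4, and consider a $G_r$-cluster meeting $[-10^3r,10^3r]$. The small $G_\ell$-clusters that it collects outside rough blocks have $O(R^{13}\eta^{1/4}\ell)=O(\ell)$ points in total.

In case (A), there are two possibilities. The cluster may contain a backbone reaching an end of $\Lambda$, and then it is large and has more than $2m$ points. Otherwise it has $O(\ell)$ points and diameter less than $3r$.

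In case (B), there is one more possibility: the middle piece, between sites $z$ and $z+s$, is not connected to the others. Its $G_r$-cluster then has $\vartheta s+O(\ell)$ points, anchor $z+O(\ell)$, and diameter at most $s+3r$. This proves the second assertion.

For $5q\le s\le R^5m$, Lemma 5(b) shows that this possibility has probability
$$w^2\Big(\frac q{es}\Big)^{2K}\big(1+O(R^{-1/2})\big)+O(\eta^{2.4}).$$
Sum over $z$ and over $s\ge vm/\vartheta+O(\ell)$. By the same lemma, the values $R^5m<s\le100r$ contribute $O(u^2R^{-5})+O(\eta^{2.3})$. On the negligible event, the number of clusters being counted is $O(r/m)$. We obtain the formula with $u$ and $\vartheta$ in place of $y$ and $\theta_m$. Lemmas 5(c) and 3(c) finish the proof. ∎

### 3.3 Second-order estimates

The recursion for $y$ requires more precision than Lemma 5(a) provides. We get it by changing the range of the edges and the length of the interval separately. Let $f_{r'}(t)$ be defined like $f(t)$, with $G_{r'}$ in place of $G_r$.

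**Lemma 7.** *For $m\le t\le4m$ and $r\le r'\le\bar r$,*
$$f_{r'}(t)=(r/r')^Kf(t)+O(\eta^2R^{-15}).$$

*Proof.* Let $W$ and $W'$ be the events with probabilities $f(t)$ and $f_{r'}(t)$. Put $\Delta=[0,t]$ and $\Delta^+=[-m,t+m]$. On $W$, no $G_\ell$-path crosses $\Delta$. So a defect lies within distance $20\ell$ of $\Delta$, and the sets $\mathcal L=\mathcal L_\Delta$ and $\mathcal R=\mathcal R_\Delta$ are defined. Every other cluster is small or contained in $\Delta$.

Let $V$ be the event that no open edge with length in $(r,r']$ joins $\mathcal L$ to $\mathcal R$. Then $W'\subset W\cap V$, and
$$\mathbb P(W\cap V)=\mathbb E[\mathbf 1_We^{-X}],\qquad X=J_r^{r'}(\mathcal L,\mathcal R).$$

We will use that $\mathbb P(W\mid G_\ell)\le Q$, where
$$Q=\exp\Big(-J_\ell^r\big(D\cap(-\infty,-3m],\ D\cap[t+3m,\infty)\big)\Big).$$
The variable $Q$ is independent of $G_\ell$ within distance $300\ell$ of $\Delta^+$. By Lemma 3(b), $\sum_j\delta_j\le m$ except with probability $O(R^{12}\eta^2)$. So (5) and $K\ge1$ give
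$$\mathbb EQ\lesssim m/r.\tag{6}$$

*The value of $X$.* Outside the interior of $\Delta$, the sets $\mathcal L$ and $\mathcal R$ are the left and right parts of $D$. By (5), the pairs with no end inside $\Delta$ contribute
$$\beta\vartheta^2\sum_{r<i\le r'}\frac{i-t+1}{i^2}+O\Big(r^{-1}\sum_j\delta_j\Big).$$
Each point of $\mathcal L\cup\mathcal R$ inside $\Delta$ contributes $\beta\vartheta\sum_{r<i\le r'}i^{-2}+O(r^{-2}\sum_j\delta_j)$, *whichever of the two sets it belongs to*.

Let $H$ be the number of points in large clusters contained in $\Delta$. The number of points of $\mathcal L\cup\mathcal R$ inside $\Delta$ is $\vartheta t+O(1+H+\sum_j\delta_j)$. The terms in $t$ therefore cancel, and
$$X=\beta\vartheta^2\ln(r'/r)+O\Big(r^{-1}\Big(1+H+\sum_j\delta_j\Big)\Big).$$

We bound the expectation of the error on $W$. By (4), $\mathbb EH\lesssim R^3\eta^2m$. By (6) and independence, $H$ and the blocks meeting $\Delta^+$ contribute $O(R^3\eta^2(m/r)^2)$. The other blocks are independent of the defects near $\Delta$, so they contribute $O(\eta^{2.9})$. The term $1/r$ is smaller still, and replacing $\beta\vartheta^2$ by $K$ costs $O(R^3\eta^2\,\mathbb P(W))=O(\eta^{2.9})$. Hence
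$$\mathbb P(W\cap V)=(r/r')^Kf(t)+O(\eta^2R^{-17}).$$

*Indirect connections.* On $(W\cap V)\setminus W'$, a self-avoiding chain of clusters leads from $\mathcal L$ to $\mathcal R$. It has at least one interior cluster, and it uses an edge longer than $r$.

Suppose that some interior cluster misses $\Delta^+$. Since the steps have length at most $\bar r$, there is then a hub in $\Lambda$ that misses $\Delta^+$. Together with the defect near $\Delta$, this is negligible.

Otherwise, some cluster $B$ is incident to an edge longer than $r$ and to another long edge, where $B$ either is contained in $\Delta$, or is small and meets $\Delta^+$. Given $G_\ell$, this has probability $O(\sum_B|B|^2/(\ell r))$. It involves different edges from those defining $Q$. By (4) and Lemma 3(a), $\mathbb E\sum_B|B|^2\lesssim R^3\eta^2m^2$. By (6), the total probability is
$$O\big(R^4\eta^2(m/r)^2\big)=O(\eta^2R^{-16}).\qquad∎$$

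Fix $r'\in[r,\bar r]$. For sets $A,B$, let $F(A,B)$ be the probability that no $G_{r'}$-path joins them.

**Lemma 8.** *Let $a_1\le a_2<d_2\le d_1$ lie in $[-5m,5m]$, with $d_2-a_2\ge m$. Let $A_i=D_{\sigma_i}\cap(-\infty,a_i]$ and $B_i=D_{\tau_i}\cap[d_i,\infty)$, where $\sigma_i,\tau_i\in\{\ell,2\ell\}$. Then*
$$\begin{aligned}&(r'/m)^K\big[F(A_1,B_1)-F(A_1,B_2)-F(A_2,B_1)+F(A_2,B_2)\big]\\&\qquad=-e^{-K}y^2\int_{a_1/m}^{a_2/m}\int_{d_2/m}^{d_1/m}(z'-z)^{-K}\,dz'\,dz+O(\eta^{2+c}).\end{aligned}$$

*Proof.* Consider the same alternating sum of indicators. In a stretch without hubs where the defects form isolated groups, a point of $D_{2\ell}$ is joined to a piece within distance $17\ell$. Indeed, two small clusters joined only to each other are too short to be large in $G_{2\ell}$. Conversely, the pieces lie in $D_{2\ell}$.

In case (A), there are no defects or rough blocks on one side of the middle third of $[a_2,d_2]$. Say this is the right side. Then $B_1$ and $B_2$ can both be replaced by the backbone on that side, and the sum vanishes.

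In case (B), let $z<z'$ be the sites and $P_0,P_1,P_2$ the pieces. The sum vanishes for the same reason, unless $z$ is within $200\ell$ of $[a_1,a_2]$ and $z'$ is within $200\ell$ of $[d_2,d_1]$. In that situation, each $A_i$ can be replaced by $P_0$ or $P_0\cup P_1$, and each $B_i$ by $P_2$ or $P_1\cup P_2$.

Let $O$ and $O'$ be the events that $z$ and $z'$ are walls at scale $r'$. The events that the two sets are not joined are as follows.

| | $P_2$ | $P_1\cup P_2$ |
|---|---|---|
| $P_0$ | $O\cup O'$ | $O$ |
| $P_0\cup P_1$ | $O'$ | $\emptyset$ |

So the sum is bounded in absolute value by $\mathbf 1_{O\cap O'}$. It equals $-\mathbf 1_{O\cap O'}$ when both sites are more than $200\ell$ inside their intervals.

By Lemma 5(b), the event $O\cap O'$ occurs together with (B) with probability
$$w^2\Big(\frac{q^2}{e(z'-z)r'}\Big)^K\big(1+O(R^{-1/2})\big)+O(\eta^{2.4}).$$
Sum over $z$ and $z'$. Only $O(R)$ pairs are near the ends of the intervals, and after normalisation they contribute $O(u^2/R)$. Lemma 5(c) completes the proof. ∎

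*Proof of Proposition 1.* (ii) By translation invariance and Lemma 6,
$$\mathbb P(m\le|\mathcal C_r(0)|<2m)=N(1)-2N(2)+\int_1^2N(v)\,dv+O(\eta^{2.4}).$$
This equals the right-hand side of (ii). Replacing $\mathcal C_r(0)$ by $\mathcal C(0)$ changes the probability by at most $(2\beta/r)\,\mathbb E[|\mathcal C_r(0)|;|\mathcal C_r(0)|<2m]$. By Lemma 3(a) and (c), this is $O(R^3\eta^2m/r)$.

(i) The scales attached to $(2m,\eta')$ are $\ell'\in\{\ell,2\ell\}$ and $r'\in\{2r,\bar r\}$. Apply Lemma 8 with $a_1=-2m$, $a_2=0$ and $d_1=d_2=2m$, and then in its mirror image. The integral vanishes. So in the difference that defines $y(2m,\eta')$, we may replace $D_{\ell'}$ by $D_\ell$, first on one side and then on the other.

Next apply Lemma 8 with $a_1=-m$, $a_2=0$, $d_2=jm$ and $d_1=(j+1)m$, for $j=1,2$. Writing
$$I_j=\int_0^1\!\!\int_0^1(j+s+s')^{-K}\,ds\,ds',$$
we obtain
$$(r'/m)^K\big[f_{r'}(4m)-f_{r'}(2m)\big]=2(r'/m)^K\big[f_{r'}(2m)-f_{r'}(m)\big]-e^{-K}(2I_1+I_2)y^2+O(\eta^{2+c}).$$
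By Lemma 7, the first term on the right is $2y+O(\eta^{2+c})$. By (ii), replacing the exponent $K(2m)$ by $K$ causes a relative error $O(\eta^2\ln R)$.

Dividing by $2^K$ proves (i) with $a(K)=(2e)^{-K}(2I_1+I_2)$. At $K=1$, we have $I_1=3\ln3-4\ln2$ and $I_2=10\ln2-6\ln3$, so $a(1)=e^{-1}\ln2$.

(iii) The estimate for $\vartheta(2m)$ follows from Lemma 3(a) and (c). For the other one, put $\rho=2m$ and $I=[0,20\rho]$, and assume (A$_0$). Restricting $G_\ell$ to $I$ can separate points of a piece from its backbone only within $O(\ell)$ of the ends of $I$.

Suppose first that no site of $I$ is at distance at least $2\rho$ from both ends. Then one backbone comes within $3\rho$ of both ends. Any other $G_\rho$-cluster of $I$ consists either of at most two small clusters, or of points within $2\rho+O(\ell)$ of one end together with small clusters attached by single edges. Its diameter is less than $5\rho$, so $I$ is good.

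The same conclusion holds if there is such a site but it is not a wall at scale $\rho$, since the two backbones are then joined inside $I$. By Lemma 5(a) and (c), it follows that $b(2m)\lesssim u+\eta^{1.3}\lesssim\eta$.

(iv) Under (A$_0$), all points of $D\cap[0,2m]$ are connected unless there is a wall at scale $r$ within $50\ell$ of $[0,2m]$. By Lemma 5, they are thus connected with probability $1-O(\eta^{1+c})$.

Let $E$ be the event that $D\cap[0,2m]$ is nonempty and lies in one finite cluster of the full graph. A point outside $D$ is connected to a point at distance $n$ only if its small cluster has an open long edge. By Lemma 3, for $0\le x<m$,
$$\mathbb P(n\in\mathcal C(0),|\mathcal C(0)|<\infty)=\mathbb P(E;\ x,x+n\in D)+O(\eta^{1+c}),$$
$$\theta_m-\theta=\mathbb P(E;\ x\in D)+O(\eta^{1+c}).$$
Average over $x$ and use Lemma 3(b). The right-hand sides become $\vartheta^2\mathbb P(E)$ and $\vartheta\,\mathbb P(E)$, with the same error. This proves (iv). ∎

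## 4 Proof of Theorem 2

We first find the sizes of the small $G_r$-clusters. We then check that, apart from the giant, the largest clusters are among them.

Let $m=m_k$ be the last scale of Section 2.2 below $n/\ln^2n$. Let $\eta=\eta_k$, with the corresponding $R,\ell,r$. By Lemma 2, $\eta$ is of order $1/\ln n$, and $n/m$ is of order $\eta^{-2}$. Applying Proposition 1(iii) and Lemma 3(a) at later scales, we get
$$b(\rho)\lesssim\eta\ \text{ for dyadic }\rho\in[r,n],\qquad\chi(r)\lesssim R\eta^2,\qquad\vartheta(r)\to\theta.\tag{7}$$
Fix $\varepsilon>0$. Call a small $G_r$-cluster *medium* if it has at least $\varepsilon n/\ln^2n$ points. We write w.h.p. for "with probability tending to $1$".

### 4.1 Sizes of the detached clusters

**Lemma 9.** *The sizes of the medium clusters anchored in $[1,n]$, multiplied by $\ln^2n/n$, converge in distribution to a Poisson process on $[\varepsilon,\infty)$ with intensity $\frac14\theta x^{-2}\,dx$.*

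*Proof.* By Lemmas 2 and 6, the expected number of rescaled sizes in $[x,\infty)$ tends to $\theta/(4x)$ for every $x\ge\varepsilon$.

Divide $[1,n]$ into intervals of length $r$. The medium clusters anchored in one interval are determined by the edges within distance $202r$ of it. Their expected number is $O(\eta^2r/m)$. By Lemma 6, the expected number of pairs of distinct medium clusters anchored within $500r$ of each other is
$$O\big((n/r)(r/m)^2\eta^{2.4}\big)=o(1).$$
Also $(n/r)(\eta^2r/m)^2=o(1)$.

These two quantities bound the error terms in the Poisson approximation for locally dependent indicators [4, Theorem 2]. We apply it to indicators indexed by an interval and one of finitely many disjoint ranges of sizes. This proves the lemma. ∎

### 4.2 The largest clusters

Let $G^n$ and $G_\rho^n$ be the subgraphs induced by $[1,n]$.

**Lemma 10.** *W.h.p., all clusters of $G_r^n$ with diameter at least $100r$ lie in one cluster of $G^n$. This cluster has $\theta n+o_{\rm p}(n)$ points.*

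*Proof.* By (7), the following two statements hold for all dyadic $\rho\in[r,n]$, except with probability $O(\eta^2n/r+\eta\ln(n/r))=o(1)$.

* No two disjoint bad $\rho$-intervals in $[1,n]$ are within distance $10^3\rho$ of each other.
* No bad $\rho$-interval is within distance $10^3\rho$ of $1$ or $n$.

Let $\rho<n/10^3$, and consider a cluster of $G_\rho^n$ with diameter at least $100\rho$. Each of its extreme points lies in a bad interval or within $20\rho$ of $1$ or $n$. The two statements then force its diameter to be at least $200\rho$. We may therefore double $\rho$ and repeat, until $10^3\rho\ge n$. At that scale, all $\rho$-intervals in $[1,n]$ are good, so all these clusters are joined to one backbone.

The resulting cluster contains $D_r\cap[102r,n-102r]$. This set has $\theta n+o_{\rm p}(n)$ points, by (7) and Chebyshev's inequality. For every fixed $j$, the cluster is w.h.p. contained in $\{x:|\mathcal C(x)|\ge j\}$, which has density $\theta_j$ by the ergodic theorem. Letting $j\to\infty$ gives the upper bound. ∎

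*Proof of Theorem 2.* Call the cluster of Lemma 10 the giant. The following events hold w.h.p.

1. No small $G_r$-cluster meeting $[1,n]$ is incident to two open edges longer than $r$. The expected number of exceptions is $O(\chi(r)n/r)=o(1)$.
2. No medium cluster meeting $[1,n]$ is incident to an open edge longer than $r$. Indeed, these clusters have $O_{\rm p}(m)$ points in total, by Lemma 9 and event 3 below.
3. The translates of $\Lambda$ centred at $1$ and $n$ contain no defect and no rough block, and each is touched by at most $R^{13}$ open long edges. No open edge longer than $r$ has an end within $100\ell$ of $1$ or $n$.

By event 3 and the proof of Lemma 6, no medium cluster comes within $200r$ of $1$ or $n$. By event 2, every medium cluster anchored in $[1,n]$ is then a cluster of $G^n$, and it is not the giant.

Conversely, let $B$ be a cluster of $G^n$ other than the giant. Suppose first that $B$ contains a point of a large $G_r$-cluster. The $G_r^n$-cluster of this point has diameter less than $100r$, so it lies within $101r$ of $1$ or $n$ and contains no backbone. It therefore consists of points within $100\ell$ of that end, together with parts of small $G_\ell$-clusters whose only long edge has length at most $r$. By event 3, no edge longer than $r$ touches it, and it has $O(\ell)$ points. So $|B|=O(\ell)=o(m)$.

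Otherwise $B$ is contained in a union of small $G_r$-clusters joined by edges longer than $r$. By event 1 there are at most two of them, and by event 2, if there are two then neither is medium.

Hence, w.h.p., the clusters other than the giant with at least $2\varepsilon n/\ln^2n$ points are exactly the medium clusters of such sizes. The limiting Poisson process has infinitely many atoms near $0$, so $\mathbb P(\mathrm x_i>2\varepsilon)\to1$ as $\varepsilon\to0$. The theorem now follows from Lemmas 9 and 10, together with $\theta=\beta^{-1/2}$. ∎

## References

[1] M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman, Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models, *J. Stat. Phys.* 50 (1988), 1–40.

[2] M. Aizenman and C. M. Newman, Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models, *Comm. Math. Phys.* 107 (1986), 611–647.

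[3] P. W. Anderson, G. Yuval and D. R. Hamann, Exact results in the Kondo problem. II, *Phys. Rev. B* 1 (1970), 4464–4473.

[4] R. Arratia, L. Goldstein and L. Gordon, Two moments suffice for Poisson approximations: the Chen–Stein method, *Ann. Probab.* 17 (1989), 9–25.

[5] J. Bertoin, Sizes of the largest clusters for supercritical percolation on random recursive trees, *Random Structures Algorithms* 44 (2014), 29–44.

[6] G. Berzunza and C. Holmgren, The asymptotic distribution of cluster sizes for supercritical percolation on random split trees, arXiv preprint, 2020.

[7] J. Bhattacharjee, S. Chakravarty, J. L. Richardson and D. J. Scalapino, Some properties of a one-dimensional Ising chain with an inverse-square interaction, *Phys. Rev. B* 24 (1981), 3862–3865.

[8] J. L. Cardy, One-dimensional models with $1/r^2$ interactions, *J. Phys. A* 14 (1981), 1407–1415.

[9] H. Duminil-Copin, C. Garban and V. Tassion, Long-range models in 1D revisited, *Ann. Inst. Henri Poincaré Probab. Stat.* 60 (2024), 232–241.

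[10] P. Falco, Kosterlitz–Thouless transition line for the two dimensional Coulomb gas, *Comm. Math. Phys.* 312 (2012), 559–609.

[11] P. Gracar and B. Lees, Rainbow percolation, arXiv:2608.12954, 2026.

[12] J. Z. Imbrie and C. M. Newman, An intermediate phase with slow decay of correlations in one dimensional $1/|x-y|^2$ percolation, Ising and Potts models, *Comm. Math. Phys.* 118 (1988), 303–336.

[13] C. M. Newman and L. S. Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$, *Comm. Math. Phys.* 104 (1986), 547–571.

[14] J. M. Kosterlitz, Phase transitions in long-range ferromagnetic chains, *Phys. Rev. Lett.* 37 (1976), 1577–1580.

[15] D. J. Thouless, Long-range order in one-dimensional Ising systems, *Phys. Rev.* 187 (1969), 732–733.
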